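\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\done}{\hspace*{20pt}$\Box$\bigskip}

\begin{document}

\title{Logarithmic Corrections to the Number and Size of Long-Range
Lattice Trees at the Upper Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider strictly self-avoiding lattice trees on $\Z^d$, $1\le d\le7$, in
which a bond of length $|x|$ has weight proportional to $|x|^{-d-\alpha}$
beyond a large distance $L$. We take $\alpha=d/4$, so that $d$ is the upper
critical dimension.

We show that the total weight of the trees with $n$ vertices is asymptotic to
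$Az_c^{-n}n^{-5/2}(\log n)^{3/13}$. After division by a constant times
$n^{2/d}(\log n)^{12/(13d)}$, the mass distribution of such a tree converges
to the $\alpha$-stable integrated super-excursion. The proof follows a
renormalization group flow for complex values of the variable conjugate to
$n$, compares the Green's function with a free one, and inverts the transform.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Lattice trees are the standard model of branched polymers. With short bonds
their upper critical dimension is eight \cite{LI}. Above this dimension, and
for sufficiently spread-out bonds, the number of trees with $n$ vertices is
asymptotic to a constant times $z_c^{-n}n^{-5/2}$ \cite{HS2}, and large trees
rescale to integrated super-Brownian excursion \cite{DS}. At the critical
dimension, field theory predicts that these laws acquire powers of $\log n$;
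see \cite{PS,RL,HNG}. To our knowledge, no such correction has been proved for
any model of branched polymers. We prove one here for trees with long-range
bonds. If bond weights decay as $|x|^{-d-\alpha}$ with $0<\alpha<2$, a
non-interacting tree has dimension $2\alpha$, and the critical dimension is
$4\alpha$.

Let $1\le d\le7$ and $\alpha=d/4$. Fix a smooth, even, positive function $h$ on
$\R^d$ with integral one. We assume that $|x|^{d+\alpha}h(x)$ is nondecreasing
along rays and equals a constant $c_h$ for $|x|\ge1$. The bond weight is
\begin{equation}
J(x)=L^{-d}h(x/L),\qquad x\in\Z^d .
\end{equation}
Thus $J$ is an exact power law, rounded off inside radius $L$. A {\em lattice
tree} $T$ is a finite tree whose vertices are distinct points of $\Z^d$. Any
two points may be joined by a bond. We identify trees that differ by a
translation, write $|T|$ for the number of vertices, and put
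\begin{equation}
J(T)=\prod_{\text{bonds }\{x,y\}}J(x-y),\qquad \tau_n=\sum_{|T|=n}J(T).
\end{equation}
Under the expectation $E_n$, a tree with $n$ vertices is chosen with
probability $J(T)/\tau_n$, and a uniformly chosen vertex is placed at the
origin.

The limit of the mass distribution is a random probability measure $\calX$ on
$\R^d$, determined by the moments of its Fourier transform:
\begin{equation}\label{ise}
E\prod_{j=1}^m\hat\calX(\xi_j)=\sum_\Gamma\int_{\R_+^{2m-1}}
S\,e^{-S^2/2}\prod_{e\in\Gamma}e^{-s_e|\xi_e|^\alpha}ds_e,
\qquad S=\sum_e s_e .
\end{equation}
Here $\Gamma$ runs over abstract trees with leaves $0,1,\dots,m$ whose other
vertices have degree three, and $\xi_e$ is the sum of the $\xi_j$ over the
leaves that the edge $e$ separates from $0$. This is the integrated
super-Brownian excursion of Aldous \cite{A}, with Brownian motion replaced by
the isotropic $\alpha$-stable process. Put
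$D=c_h\int(1-\cos x_1)|x|^{-d-\alpha}dx$. Our main result is the following.

\begin{theorem}\label{main}
Let $1\le d\le7$ and $\alpha=d/4$. If $L$ is sufficiently large, there are
positive constants $z_c$ and $A$ such that, as $n\to\infty$:
\begin{itemize}
\item[(1)] $\tau_n\sim A\,z_c^{-n}\,n^{-5/2}(\log n)^{3/13}$.
\item[(2)] Under $E_n$, the measure $n^{-1}\sum_{x\in T}\delta_{x/R_n}$
converges in law to $\calX$, where
\begin{equation}\label{Rn}
R_n=L\Big(\sqrt{2\pi}\,DA\,n^{1/2}(\log n)^{3/13}\Big)^{1/\alpha}.
\end{equation}
\end{itemize}
\end{theorem}

So self-avoidance swells the tree by a factor of order $(\log n)^{12/(13d)}$
and leaves its limiting shape unchanged.
\bigskip

{\bf Conventions.} The constants $c,C$ and those implied by $O(\cdot)$ and
$\asymp$ are independent of $L$, except in Section~3 and in limits as
$t\to\infty$. They may depend on $d$, on $h$, and on a fixed order $k$ or $m$.
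Lattice momenta $p$ lie in $[-\pi,\pi]^d$, and $\int dp$ is normalized to total
mass one. We often omit the scale subscript $t$.

\subsection{Green's functions and the size of a tree}

We switch on the bonds in order of their length. The function
$\varphi=\alpha^{-1}((d+\alpha)h+x\cdot\nabla h)$ is smooth, even and
nonnegative. It has integral one and is supported in the unit ball. For
$t\ge0$ put $r_t=Le^t$, and define a number $\lambda_t$ and a probability
distribution $\varphi_t$ on $\Z^d$ by
$\lambda_t\varphi_t(x)=\alpha e^{-\alpha t}r_t^{-d}\varphi(x/r_t)$. Let
\begin{equation}
J_t=\int_0^t\lambda_s\varphi_s\,ds,\qquad \Lambda_t=\int_t^\infty\lambda_s\,ds .
\end{equation}
Then $J_0=0$ and $J_\infty=J$. We have $\|\varphi_t\|_\infty\le Cr_t^{-d}$, and
Poisson summation gives, for every $k$,
\begin{equation}\label{poisson}
\lambda_t=\alpha e^{-\alpha t}(1+O(r_t^{-k})),\qquad
\hat\varphi_t(p)=\hat\varphi(r_tp)+O(r_t^{-k}).
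\end{equation}
In particular, $\int|\hat\varphi_t(p)|(1+r_t^2|p|^2)\,dp\le Cr_t^{-d}$.

Given an activity $z_t$, let $\nu_t(T)=z_t^{|T|}J_t(T)$. Write
$\nu_t(f)=\sum_T\nu_t(T)f(T)$ and $M_k=\nu_t(|T|^k)$. A {\em trajectory} is a
solution of
\begin{equation}\label{traj}
\partial_tz_t=-\lambda_tM_1z_t .
\end{equation}
This decrease in the activity compensates for the small trees which the new
bonds attach to a large one. Define
\begin{equation}
N=\frac{M_3}{M_2},\qquad w=\frac{M_3}{M_2^3},\qquad \eta=L^{-d}w^2 .
\end{equation}
Here $N$ is the typical mass of a large tree at scale $t$, and $w$ is the
effective branching rate. With $\rho_T(p)=\sum_{x\in T}e^{ip\cdot x}$, the
one-point function and the Green's function are
\begin{equation}
\Phi_t(\zeta)=\nu_t\big(|T|(e^{\zeta|T|}-1)\big),\qquad
G_t(p,\zeta)=\nu_t\big(|\rho_T(p)|^2e^{\zeta|T|}\big),
\end{equation}
for complex $\zeta$. Note that $G_t(0,\zeta)=\Phi_t'(\zeta)$. The first
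proposition, proved in Section~4, constructs a {\em critical trajectory}.

\begin{proposition}\label{crit}
If $L$ is large, there is a trajectory, defined for all $t\ge0$, with the
following properties.
\begin{itemize}
\item[(1)] $z_t\asymp1$, $w\le C$ and $N^2r^{-d}\asymp\eta$. Moreover
$\Lambda M_2=1+O(\eta)$, $\lambda M_2=\alpha+O(\eta)$, and
$$
\partial_t\log M_2=\alpha+O(\eta),\qquad \partial_t\log N=2\alpha+O(\eta),
\qquad \partial_t\log w=O(\eta).
$$
\item[(2)] $M_{k+2}\le8^k(k+1)!\,M_2N^k$ for all $k\ge0$, and
$$
\Xi\equiv\nu_t\Big(\sum_{a,b\in T}|a-b|^2\Big)\le Cr^2M_2 .
$$
\item[(3)] $\tilde z_t\equiv z_te^{-\Lambda M_1}$ has a limit $z_c>0$, and
$\log(z_c/\tilde z_t)=O(Nr^{-d})$.
\item[(4)] If $|\theta|\le1/(768N)$, then
$-{\rm Re}\,\Phi_t(i\theta)\ge cM_3\theta^2$. If $1/(768N)\le|\theta|\le\pi$,
then $-{\rm Re}\,\Phi_t(i\theta)\ge c|\theta|^{1/2}$.
\end{itemize}
\end{proposition}

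The remaining statements refer to this trajectory. Part (2) implies, for
$0\le s<1/(8N)$ and real $k\ge2$,
\begin{gather}
\nu(|T|^2e^{s|T|})\le\frac{M_2}{(1-8Ns)^2},\qquad
\nu\big(|T|^ke^{|T|/(32N)}\big)\le CM_2N^{k-2},\label{expmom}\\
\nu\big(|T|^2-|\rho_T(p)|^2\big)\le Cr^2|p|^2M_2 .\label{gyr}
\end{gather}
Hence $|\Phi_t'(\zeta)-M_2|\le M_2/4$ for $|\zeta|\le1/(256N)$. It follows that
$\Phi_t$ has an analytic inverse $Z_t(\psi)$ on the disc
\begin{equation}
|\psi|\le\psi_t\equiv\frac{M_2}{512N},
\end{equation}
with $|Z_t(\psi)|\le2|\psi|/M_2$, $Z_t'(0)=1/M_2$ and $Z_t''(0)=-w$.

We shall compare $G_t$ with the free Green's function
\begin{equation}
G^0_t(p,\psi)=\frac1{e^{-\alpha t}K(r_tp)-w_t\psi},
\end{equation}
where
$$
K(q)=D|q|^\alpha+\hat h(q)
=1+\int\big(c_h|x|^{-d-\alpha}-h(x)\big)(1-\cos q\cdot x)\,dx .
$$
These two expressions and the definition of $\varphi$ show that
\begin{equation}\label{K}
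1\le K(q)\le1+C|q|^2,\qquad \alpha K-q\cdot\nabla K=\alpha\hat\varphi,\qquad
\lim_{|q|\to\infty}|q|^{-\alpha}K(q)=D .
\end{equation}
The next proposition says that, to leading order, self-avoidance acts on the
Green's function only through the effective parameter $w_t$. Put
$t_0=L^{d/2}$.

\begin{proposition}\label{green}
For $t\ge t_0$ and all complex $\psi$ with $|\psi|\le\psi_t$,
$$
|G_t(p,Z_t(\psi))-G^0_t(p,\psi)|\le C\eta^{1/32}(1+r^2|p|^2)M_2 .
$$
\end{proposition}

A second effective parameter measures the excluded volume. For two trees $T$
and $S$, let $T-S$ be the set of differences of their vertices. It consists of
the translations of $S$ that hit $T$. Define
\begin{equation}
\sigma_{T,S}(p)=\sum_{v\in T-S}e^{ip\cdot v},\qquad
\Delta=\frac{\nu\otimes\nu\big(|T|\,|S|\,|T-S|\big)}{M_2^2}\in(0,1].
\end{equation}
We have $\Delta_0=1$. The following law of large numbers lets us replace the
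event that two trees meet by $\Delta$ times the number of their intersections.

\begin{proposition}\label{lln}
For all $t$ we have $|\partial_t\Delta|\le C\eta$. For $t\ge t_0$,
$$
\nu\otimes\nu\Big(\big|\sigma_{T,S}(p)-\Delta\rho_T(p)\overline{\rho_S(p)}
\big|^2\Big)\le C\eta\,(1+r^2|p|^2)M_2^2 .
$$
\end{proposition}

Together these two propositions determine the flow of $w$ and $\Delta$ to
second order. The coupling constant is $g=\Delta\eta$.

\begin{proposition}\label{flow}
Let $\Omega=|S^{d-1}|/(4(2\pi)^dD^4)$ and
$\epsilon=\eta^{1/32}+\eta^{1/3}\Delta^{-2}$.
\begin{itemize}
\item[(1)] For $t\ge t_0$,
$$
\partial_t\log w=-12\,\Omega g\,(1+O(\epsilon)),\qquad
\partial_t\log\Delta=-2\,\Omega g\,(1+O(\epsilon)).
$$
\item[(2)] As $t\to\infty$, $g\sim1/(26\,\Omega t)$, and $t^{6/13}w_t$ has a
finite positive limit.
\end{itemize}
\end{proposition}

Propositions \ref{green}--\ref{flow} are proved in Section~5. In Section~3 we
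invert the transform and find that $\tau_nz_c^n\sim(2\pi w_t)^{-1/2}n^{-5/2}$,
at a scale $t\sim(\log n)/(2\alpha)$. This is the source of the exponent
$3/13$.

\subsection{Additional remarks}

The strategy comes from the work of Brydges and Imbrie \cite{BI1} on a
hierarchical self-avoiding walk. They tune a flow to its critical point, show
for complex killing rates that the Green's function is close to a free one with
an effective parameter, and obtain fixed-length asymptotics by Laplace
inversion. We use the complex variable in two places. Cauchy's estimate turns
Proposition~\ref{green} into the derivative bounds needed for the flow, and a
contour integral isolates a single value of $n$, with no Tauberian step.

Two limitations should be stated. We need $L$ to be large, so that $\eta$
starts out small. Also, we prove nothing about short-range trees in eight
dimensions, because our flow requires long bonds at every scale. The predicted
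exponent there is $1/3$, the field strength being renormalized as well. We have
not found the value $3/13$ in the literature.
\bigskip

{\bf Related work.} The closest method is that of Hutchcroft \cite{H}, who
found the logarithmic corrections for long-range percolation at $d=3\alpha$,
with no small parameter. From his work we take the idea of differentiating in
the cutoff of a long-range kernel and expanding the moment equations to second
order. The present model has a different critical dimension, an activity that
must flow with the cutoff, and an excluded volume that is itself renormalized.
Continuous flows for sums over trees go back to Brydges and Kennedy \cite{BK}.
Hara and Slade \cite{HS1,HS2} and Derbez and Slade \cite{DS} treated lattice
trees above eight dimensions by the lace expansion, and we identify the limit
through its moments as in \cite{DS}. Brydges and Imbrie \cite{BI2} proved the
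dimensional reduction of \cite{PS} for continuum branched polymers, which gives
exact exponents in two and three dimensions. For weakly self-avoiding walk, see
\cite{BBS} at the critical dimension and \cite{S} for a long-range model below
it.

\section{Number and Size of Trees of Non-interacting Blocks}

In this section we drop the avoidance between the different parts of a tree and
solve the resulting model. Fix $0\le t<t'\le\infty$, and put $J^>=J_{t'}-J_t$
and $\Lambda=\sum_xJ^>(x)$. Expand each factor $J_t+J^>$ in $J_{t'}(T)$, and
call a bond {\em long} if it receives $J^>$. Deleting the long bonds leaves
subtrees, which we call {\em blocks}.

A {\em free tree} rooted at $v$ is defined recursively. It has a block $T\ni v$,
which is a lattice tree of weight $J_t(T)$. Each vertex $x$ of this block
carries an ordered list of $j\ge0$ long bonds $(x,x+u)$, with a weight $J^>(u)$
for each bond and a factor $1/j!$ for the list. A free tree is rooted at the
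far end of each of these bonds. Blocks are allowed to overlap, and vertices are
counted with multiplicity. Let $n\tau_n^0$ be the total weight of the free
trees rooted at $0$ with $n$ vertices, and let $E_n^0$ be the corresponding
expectation. The free trees with disjoint blocks sum exactly to the rooted
lattice trees with kernel $J_{t'}$.

Put $F_t(z)=\sum_T|T|z^{|T|}J_t(T)$. The series $Y(z)=\sum_nn\tau_n^0z^n$
satisfies
\begin{equation}\label{Y}
Y=F_t(W),\qquad W=ze^{\Lambda Y}.
\end{equation}
Iterating this equation from $Y=0$, we see that
\begin{equation}\label{open}
F_t(ze^{\Lambda y})\le y\quad\text{implies}\quad F_{t'}(z)\le y .
\end{equation}
Since $F_0(z)=z$, there is in particular a constant $c>0$ with
$F_\infty(c)\le1$.

Now take $t'=\infty$, so that $\Lambda=\Lambda_t$. Given $p_1,\dots,p_m$, we
define a function $H(\zeta)$. For $m=1$ it is
$G(p_1,\zeta)/(1-\hat J^>(p_1)G(p_1,\zeta))$. For $m\ge2$,
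\begin{equation}\label{H}
H(\zeta)=\sum_\Gamma\ \prod_{v}V_v(\zeta)\prod_{e\text{ inner}}\hat J^>(p_e)
\prod_{e}\frac1{1-\hat J^>(p_e)G(p_e,\zeta)} .
\end{equation}
The sum is over trees $\Gamma$ with leaves $0,\dots,m$ whose other vertices $v$
have degree at least three. An edge is inner if it contains no leaf, and $p_e$
is defined like $\xi_e$ in (\ref{ise}). The vertex factor is
$$
V_v(\zeta)=\nu_t\Big(e^{\zeta|T|}\prod_{e\ni v}\rho_T(\pm p_e)\Big),
$$
with the minus sign on the edge that leads towards $0$.

\begin{proposition}\label{free}
\begin{itemize}
\item[(1)] $\tau_n=\tau_n^0(1+O(n^2r_t^{-d}))$, and the laws $E_n$ and $E_n^0$
differ by $O(n^2r_t^{-d})$ in total variation.
\item[(2)] If $|\hat J^>(p_e)|M_2<1$ for every $p_e$ that occurs, then
\begin{equation}\label{inv}
n\tau_n^0\tilde z_t^{\,n}\,E_n^0\prod_{j=1}^m\rho_T(p_j)
=\int_{-\pi}^\pi H(i\theta)\big(1-\Lambda\Phi_t'(i\theta)\big)
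e^{n\Lambda\Phi_t(i\theta)-in\theta}\,\frac{d\theta}{2\pi}.
\end{equation}
The formula also holds for $m=1$ and $p_1=0$, with $H(1-\Lambda\Phi')$ read as
$\Phi'$.
\end{itemize}
\end{proposition}

{\em Proof.} Condition on everything except the displacements of the long
bonds. These are then independent, with law $J^>/\Lambda\le Cr_t^{-d}$. Two
vertices in different blocks are separated by a long bond, so they coincide
with probability at most $Cr_t^{-d}$. Summing over pairs proves (1).

For (2), expand the product by marking $m$ vertices. Retain the blocks and long
bonds that meet the paths from the root to the marks. The rest of the free tree
sums to a factor $e^{\Lambda Y}$ at each retained vertex, which replaces $z$ by
$W$. The ports of a retained block are the root, the marks and the ends of
retained long bonds that lie in it. Blocks with at least three ports form the
vertices of $\Gamma$. A block with two ports contributes $G$, and chains of
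such blocks sum to the geometric series in $H$. Thus $H$, regarded as a power
series in $W=z_te^\zeta$, is the generating function of
$n\tau_n^0E_n^0\prod_j\rho_T(p_j)$. By (\ref{Y}) and the Lagrange--B\"urmann
formula \cite[Appendix A.6]{FS},
$$
[z^n]H=[W^n]\;H\cdot\big(1-\Lambda WF_t'(W)\big)\,e^{n\Lambda F_t(W)} .
$$
We have $F_t(W)=M_1+\Phi_t(\zeta)$ and $WF_t'(W)=\Phi_t'(\zeta)$. Since
$|G|\le M_2$ for $|W|\le z_t$, there is no pole in this disc, and Cauchy's
formula on its boundary gives (\ref{inv}). \done

\section{Number and Size of the Self-Avoiding Tree}

{\em Proof of Theorem \ref{main}.} We use Propositions \ref{crit} and
\ref{flow}. For large $n$ choose $t$ so that $N_tw_t^{-2/3}=n$, and put
$$
\delta=(N/n)^{1/2}=w^{1/3}.
$$
Since $N=wM_2^2$ and $M_2\sim e^{\alpha t}$, we have
$t\sim(\log n)/(2\alpha)$. Also
$$
\delta\to0,\qquad \eta=O(\delta^6),\qquad n^2r^{-d}=O(\delta^2).
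$$
By Propositions \ref{crit}(3) and \ref{free}(1), we may therefore replace
$\tau_n,z_c,E_n$ by $\tau_n^0,\tilde z_t,E_n^0$.

Substitute $\theta=\delta y/N$ in (\ref{inv}). Taylor's formula and
Proposition~\ref{crit}(1, 2) give
\begin{equation}\label{gauss}
n\Lambda\Phi(i\theta)-in\theta
=-\tfrac12y^2+O\big(\eta\delta^{-1}|y|+\eta y^2+\delta|y|^3\big).
\end{equation}
We have $n\Lambda M_3\theta^2\asymp y^2$ and
$n\Lambda|\theta|^{1/2}=\delta^{-3/2}\Lambda N^{1/2}|y|^{1/2}\asymp|y|^{1/2}$.
So Proposition~\ref{crit}(4) implies that, on the whole contour,
\begin{equation}\label{dom}
\big|e^{n\Lambda\Phi(i\theta)}\big|\le\exp\big(-c\min\{y^2,|y|^{1/2}\}\big).
\end{equation}

Take first $m=1$ and $p_1=0$. Then $|\Phi'(i\theta)|\le M_2$, and
$\Phi'(i\theta)/M_2\to1$ for fixed $y$. Dominated convergence yields
\begin{equation}\label{count}
n^2\tau_nz_c^n\sim\frac{M_2\delta}{N\sqrt{2\pi}}=(2\pi nw_t)^{-1/2}.
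\end{equation}
With Proposition~\ref{flow}(2), this proves (1).

For (2), put $p_j=\xi_j/R_n$, and assume that no nonempty partial sum of the
$\xi_j$ vanishes. Comparison of (\ref{Rn}) with (\ref{count}) shows that
$R_n^\alpha\sim DL^\alpha(n/w)^{1/2}\sim Dr^\alpha/\delta$. Hence
$D|rp_e|^\alpha\sim\delta|\xi_e|^\alpha$, and $|rp_e|^2=o(\delta)$ because
$\alpha<2$. By (\ref{poisson}) and (\ref{K}),
$$
\hat J^>(p_e)=e^{-\alpha t}\big(\hat h(rp_e)+O(r^{-d})\big)
=\Lambda\big(1-\delta|\xi_e|^\alpha+o(\delta)\big).
$$
Thus Proposition~\ref{free}(2) applies, and on the whole contour
$$
|1-\hat J^>(p_e)G(p_e,i\theta)|\ge c\delta,\qquad
|1-\Lambda\Phi'(i\theta)|\le C\delta(1+|y|).
$$
For fixed $y$, Taylor's formula and (\ref{gyr}) give
$$
1-\hat J^>(p_e)G(p_e,i\theta)=\delta(|\xi_e|^\alpha-iy)+o(\delta),\qquad
1-\Lambda\Phi'(i\theta)=-i\delta y+o(\delta).
$$
A vertex of degree $k$ satisfies $|V_v|\le M_k\le CM_2N^{k-2}$. For $k=3$, the
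Cauchy--Schwarz inequality gives, for fixed $y$,
$$
|V_v-M_3|\le|\theta|M_4+C\max_e|p_e|\,(M_4\Xi)^{1/2}=o(M_3).
$$

Let $m\ge2$, and suppose $\Gamma$ has $l$ vertices besides its leaves. Then it
has $m+l$ edges, of which $l-1$ are inner, and $\sum_v(\deg v-2)=m-1$. Its
contribution to $H(1-\Lambda\Phi')/(M_2n^{m-1})$ is therefore
$O(\delta^{m-1-l}(1+|y|))$. Only the trees with $l=m-1$ survive, and these are
the trees in (\ref{ise}). Dividing (\ref{inv}) by (\ref{count}) and using
(\ref{gauss}) and (\ref{dom}), we obtain
$$
\lim_{n\to\infty}E_n\prod_{j=1}^m\frac{\rho_T(p_j)}n
=\sum_\Gamma\int_{\R}(-iy)\prod_{e\in\Gamma}\frac1{|\xi_e|^\alpha-iy}\;
\frac{e^{-y^2/2}}{\sqrt{2\pi}}\,dy .
$$
The same estimates give this for $m=1$. Write each factor of the product as
$\int_0^\infty e^{-s_e(|\xi_e|^\alpha-iy)}ds_e$. The integral over $y$ then
equals $Se^{-S^2/2}$, so the limit is (\ref{ise}).

This limit is continuous in $\xi$ and equals one at $\xi=0$, and the
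convergence holds for almost every $\xi$. By L\'evy's theorem all the moment
measures converge weakly. The first moment measure gives tightness, and a
random probability measure is determined by its moment measures. This proves
(2). \done

\section{The Flow and its Critical Trajectory}

Let $\calO$ be the set of $(t,z)\in[0,\infty)\times(0,\infty)$ such that
$F_t(z')<\infty$ for some $z'>z$. By (\ref{open}) it is relatively open. On
compact subsets of $\calO$, the moments and their termwise derivatives converge
geometrically. So as long as trajectories stay in $\calO$ they exist, depend
continuously on $z_0$, and do not cross.

Given trees $T,T'$, vertices $x\in T$, $y\in T'$ and $u\in\Z^d$, put
$T^*=T'+x+u-y$. Let $I$ be the indicator that $T$ and $T^*$ share a vertex.
From now on $n=|T|$, $n'=|T'|$, and
$$
\langle f\rangle=\sum_{T,T'}\nu(T)\nu(T')\sum_{x,y,u}\varphi_t(u)f .
$$
Differentiating $J_t(T)$ selects a bond, whose removal leaves two disjoint
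trees. Together with (\ref{traj}) this gives, for a translation invariant
function $f$ of the vertex set,
\begin{equation}\label{master}
\partial_t\nu(f)=\frac\lambda2
\big\langle(1-I)f(T\cup T^*)-f(T)-f(T')\big\rangle .
\end{equation}
For given $x$ and $y$, at most $nn'$ values of $u$ have $I=1$. Therefore
\begin{equation}\label{hit}
\sum_{x,y,u}\varphi_t(u)I\le Cr^{-d}n^2n'^2 .
\end{equation}
With $\calI(\zeta)=\langle Ie^{\zeta(n+n')}\rangle$, the moments satisfy
\begin{equation}\label{moments}
\partial_tM_k=\frac\lambda2\sum_{j=1}^{k-1}\binom kjM_{j+1}M_{k-j+1}
-\frac\lambda2\calI^{(k)}(0),\qquad k\ge1 .
\end{equation}

Part (1) of the following lemma is a standard tree-graph bound
\cite{AN,BFG}.

\begin{lemma}\label{apriori}
\begin{itemize}
\item[(1)] For every $(t,z)\in\calO$ we have $M_3\le z^{-2}M_2^3$.
\item[(2)] There is $\eta_*>0$ with the following property. If
$N^2r^{-d}\le\eta_*$ along a trajectory on $[0,t_1]$, then on this interval
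$M_{k+2}\le8^k(k+1)!\,M_2N^k$ for all $k$, and
\begin{equation}\label{first}
\begin{split}
\partial_t\log M_2&=\lambda M_2\big(1+O(N^2r^{-d})\big),\\
\partial_t\log N&=\lambda M_2\big(2+O(N^2r^{-d})\big).
\end{split}
\end{equation}
\end{itemize}
\end{lemma}

{\em Proof.} Cut a tree with three marked vertices at their median. This
produces three subtrees, each containing the median and one mark. Dropping
their mutual avoidance gives (1).

For (2), let $b_k=M_{k+2}/((k+1)!\,M_2N^k)$. Then $b_1=\frac12$, and at $t=0$ we
have $b_k\le\frac12$ for all $k\ge1$. As long as $b_2\le8^2$ and $b_3\le8^3$,
(\ref{hit}) and (\ref{moments}) imply (\ref{first}). If $\eta_*$ is small, the
logarithmic derivative of $M_2N^k$ is then at least
$\frac9{10}(2k+1)\lambda M_2$. Dropping the last term of (\ref{moments}), we
find for $k\ge2$ that
$$
\partial_tb_k\le(k+2)\lambda M_2
\Big(-\frac18b_k+\frac12\sum_{l=1}^{k-1}b_lb_{k-l}\Big).
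$$
By induction $b_k\le\beta_k$, where $\beta_1=\frac12$ and
$\beta_k=4\sum_l\beta_l\beta_{k-l}$. This is the Catalan recursion, and
$\beta_k\le2^{k-2}4^{k-1}<8^k$. Hence the assumption on $b_2$ and $b_3$ never
fails. \done

{\em Proof of Proposition \ref{crit}.} Take
$\frac12\le\Lambda_0z_0\le2$, and follow the trajectory while
$\frac12\le\Lambda M_2\le2$. By (\ref{moments}), $M_1$ is nonincreasing. So
$z_0e^{-\Lambda_0z_0}\le z_t\le z_0$, and Lemma~\ref{apriori}(1) gives
$w\le C$. As $d=4\alpha$,
$$
N^2r^{-d}=w^2M_2^4r^{-d}\asymp\eta\le CL^{-d}.
$$
Thus Lemma~\ref{apriori}(2) applies when $L$ is large. The resulting
exponential moment bound keeps the trajectory in a compact subset of $\calO$ on
bounded time intervals. We have
$$
\partial_t(\Lambda M_2)=\lambda M_2\big(\Lambda M_2(1+O(L^{-d}))-1\big).
$$
This is positive when $\Lambda M_2=2$ and negative when $\Lambda M_2=\frac12$.
The sets of $z_0$ that exit above and below are therefore relatively open,
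disjoint and nonempty. By connectedness some $z_0$ never exits, and we fix it.

By (\ref{first}), $\partial_t\log w=O(\eta)$. Consequently
\begin{equation}\label{slow}
|\partial_t\eta^{-1}|\le C,\qquad \eta_s\le\eta_te^{CL^{-d}|s-t|}.
\end{equation}
Integrating $-\partial_tM_2^{-1}=\lambda(1+O(\eta))$ from $t$ to $\infty$ gives
$\Lambda M_2=1+O(\eta)$. Since $N\ge1$ we have $r^{-d}\le C\eta$, and the rest
of (1) follows from (\ref{poisson}) and (\ref{first}).

The moment bounds in (2) are Lemma~\ref{apriori}(2). To bound $\Xi$, use
(\ref{master}) and drop the terms containing $I$. For $a\in T$ and $b\in T'$,
the displacement in the joined tree is $(a-x)-u-(b-y)$. The cross terms in its
square sum to zero by symmetry, so
$$
\partial_t\Xi\le2\lambda M_2\Xi+\lambda r^2M_2^2 .
$$
The source is $O(r^2M_2)$, which grows at rate $2+\alpha+O(L^{-d})$. This
exceeds $2\lambda M_2=2\alpha+O(L^{-d})$. As $\Xi_0=0$, we obtain (2).

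Next, $\partial_t\log\tilde z_t=\frac12\Lambda\lambda\calI'(0)=O(Nr^{-d})$. The
quantity $Nr^{-d}$ decays at rate $2\alpha+O(L^{-d})$, which proves (3).

For (4), fix $t$ and let $0<z\le z_t$. The trajectories starting below $z_0$
stay below the critical one, and by continuity one of them passes through
$(t,z)$. Now $N$ is nondecreasing in the activity, since $z\partial_zN$ is a
variance. So Lemma~\ref{apriori}(2) applies to this trajectory, and
$M_4\le384M_3N$ at $(t,z)$. At least half of $M_3(z)$ therefore comes from
trees with $|T|\le768N(z)$. Since $1-\cos s\ge s^2/3$ for $|s|\le1$,
\begin{equation}\label{lower}
-{\rm Re}\,\Phi_t(i\theta)=\nu_t\big(|T|(1-\cos\theta|T|)\big)
\ge\tfrac16\theta^2M_3(z)\quad\text{if }768N(z)|\theta|\le1 .
\end{equation}
The choice $z=z_t$ gives the first claim.

If $2\le1/(768|\theta|)\le N_t$, choose $z$ with $N(z)=1/(768|\theta|)$. This is
possible, and it forces $z\ge c$, because the bound $F_\infty(c)\le1$ shows
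that $N(z)\to1$ as $z\to0$, uniformly in $t$. Lemma~\ref{apriori}(1) gives
$M_3(z)\ge zN(z)^{3/2}$, so (\ref{lower}) is at least $c|\theta|^{1/2}$. For
$1/1536\le|\theta|\le\pi$, the one-vertex tree alone contributes
$z_t(1-\cos\theta)\ge c$. \done

\section{The Coupling Constant Flow}

We work on the critical trajectory. By (\ref{slow}),
$\eta_t\ge c/(t+L^d)$. Hence for $t\ge t_0$ we have $8\log(1/\eta_t)\le t$ and
$1/N_t\le\eta_t$. Moreover, if $0\le t-s\le8\log(1/\eta_t)$, then
\begin{equation}\label{window}
\eta_s\asymp\eta_t,\qquad M_2(s)\asymp e^{-\alpha(t-s)}M_2(t),\qquad
\psi_s\asymp e^{\alpha(t-s)}\psi_t .
\end{equation}
We write $q=r_tp$. Moments are estimated throughout by (\ref{expmom}).
\bigskip

{\em Proof of Proposition \ref{green}.} For $|\zeta|\le1/(256N)$,
(\ref{master}) and (\ref{hit}) give
\begin{align*}
\partial_t\Phi&=\lambda\Phi\Phi'-\tfrac12\lambda\big(\calI'(\zeta)-\calI'(0)\big),\\
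\partial_tG&=\lambda\hat\varphi_t(p)G^2+\lambda\Phi\,\partial_\zeta G+O(\eta M_2).
\end{align*}
The term $\hat\varphi_tG^2$ comes from the cross terms in
$|\rho_T+\rho_{T^*}|^2$, summed over $x,y,u$. Fix $\psi$ with
$|\psi|\le\psi_t$. Since $\psi_s$ decreases with $s$, $Z_s(\psi)$ is defined
for all $s\le t$. The first equation and (\ref{hit}) show that
$\partial_sZ_s=-\lambda\psi+O(\eta/N)$. As $|\partial_\zeta G|\le CM_2N$, the
function $\gamma_s=G_s(p,Z_s(\psi))$ obeys
\begin{equation}\label{riccati}
\partial_s\gamma=\lambda\hat\varphi_s(p)\gamma^2+O(\eta M_2).
\end{equation}
By (\ref{K}),
$\partial_s(1/G^0_s)=-\alpha e^{-\alpha s}\hat\varphi(r_sp)-\psi\,\partial_sw$,
so $G^0_s(p,\psi)$ also satisfies (\ref{riccati}). Both solutions are bounded
by $M_2(1+C\eta+C|\psi|/\psi_s)$.

Let $\ell=\frac14\log(1/\eta_t)$ and $s=t-\ell$. The integrals of $\eta$ and of
$|\psi|/\psi_{s'}$ over $s'\in[s,t]$ are bounded. So Gronwall's inequality and
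(\ref{window}) give
\begin{equation}\label{gronwall}
\frac{|\gamma_t-G^0_t|}{M_2(t)}
\le Ce^{\alpha\ell}\Big(\frac{|\gamma_s-G^0_s|}{M_2(s)}+\eta\Big).
\end{equation}
At time $s$ and $p=0$, both functions equal
$M_2(1+wM_2\psi+O(|\psi/\psi_s|^2+\eta))$. Changing the momentum from $0$ to
$p$ changes each by at most $CM_2|r_sp|^{15/8}$. For $G_s^0$ this follows from
(\ref{K}). For $\gamma_s$ it follows from (\ref{expmom}), (\ref{gyr}) and
H\"older's inequality:
$$
\nu\big((n^2-|\rho_T|^2)e^{|\zeta|n}\big)
\le\nu\big(n^2-|\rho_T|^2\big)^{15/16}\,\nu\big(n^2e^{16|\zeta|n}\big)^{1/16}.
$$
The right side of (\ref{gronwall}) is therefore at most
$$
Ce^{\alpha\ell}\big(|q|^{15/8}e^{-15\ell/8}+e^{-2\alpha\ell}+\eta\big).
$$
Since $\frac14\le\alpha\le\frac74$, this is at most $C(1+|q|^2)\eta^{1/32}$.
\done

For the next proof we need to differentiate inner products of nearly additive
functions. Fix $p$, and consider functions of a finite set with
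$f(T+v)=e^{ip\cdot v}f(T)$. Put $(f_1,f_2)=\nu(f_1\bar f_2)$. Say that $f$ has
{\em type} $(a,b)$ if $|f(T)|\le a|T|$ and, for all $T,T',x,y$,
$$
\sum_u\varphi_t(u)(1-I)\,|f(T\cup T^*)-f(T)-f(T^*)|\le ab\,r^{-d}nn' .
$$
The function $\rho$ has type $(1,b)$ for every $b$.

\begin{lemma}\label{inner}
If $f_1$ and $f_2$ do not depend on $t$ and have types $(a_1,b)$ and $(a_2,b)$
at time $t$, then
$$
\partial_t(f_1,f_2)=\lambda\hat\varphi_t(p)\,(f_1,\rho)(\rho,f_2)
+O\big(a_1a_2\,\eta M_2(1+b/N)\big).
$$
\end{lemma}

{\em Proof.} In (\ref{master}), replace each $f_j(T\cup T^*)$ by
$f_j(T)+f_j(T^*)$, and then replace $1-I$ by $1$. By (\ref{hit}) and the
definition of type, the total error is at most
$$
C\lambda a_1a_2r^{-d}\,\nu\otimes\nu\big(n^2n'^2(n+n')(b+n+n')\big),
$$
which has the stated order. The diagonal terms cancel against the last two
terms of (\ref{master}). The two cross terms give the main term, because
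$\sum_{x,y,u}\varphi_t(u)e^{-ip\cdot(x+u-y)}
=\hat\varphi_t(p)\overline{\rho_T}\rho_{T'}$. \done

{\em Proof of Proposition \ref{lln}.} For a constant $\kappa\in[0,1]$, put
$$
e_{T,S}=\sigma_{T,S}-\kappa\rho_T\overline{\rho_S}=\overline{e_{S,T}} .
$$
As a function of $T$, its failure to be additive is at most
$|(T-S)\cap(T^*-S)|$. The sum of this quantity over $u$ is at most $nn'|S|^2$.
So $e_{\cdot,S}$ has type $(2|S|,C|S|)$, and $f(T)=\nu_S(e_{T,S}\rho_S)$ has
type $(2M_2,CN)$. Here $\nu_S$ denotes the sum over $S$. Define
$$
X_1=(f,\rho),\qquad X_2=(f,f),\qquad X_3=\nu\otimes\nu(|e|^2).
$$
Apply Lemma~\ref{inner} to each factor of $\nu$ in turn. Writing
$G=G_t(p,0)\in[0,M_2]$, we first get
$$
\partial_tf(T)=\lambda\hat\varphi_tGf(T)+O\big(\eta M_2|T|(1+|T|/N)\big),
$$
and then
\begin{align*}
\partial_tX_1&=2\lambda\hat\varphi_tGX_1+O(\eta M_2^2),\\
\partial_tX_2&=2\lambda\hat\varphi_tGX_2+\lambda\hat\varphi_t|X_1|^2+O(\eta M_2^3),\\
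\partial_tX_3&=2\lambda\hat\varphi_tX_2+O(\eta M_2^2).
\end{align*}
For $p=0$ and $\kappa=0$ we have $X_1=\Delta M_2^2$, so the first equation
proves $|\partial_t\Delta|\le C\eta$.

In general the ratios $x_1=|X_1|/M_2^2$, $x_2=X_2/M_2^3$ and $x_3=X_3/M_2^2$
are at most $4$. They satisfy
\begin{equation}\label{triangle}
\begin{split}
\partial_tx_1&\le C\eta,\\
\partial_tx_2&\le-\alpha x_2+\alpha x_1^2+C\eta,\\
\partial_tx_3&\le-2\alpha x_3+2\alpha x_2+C\eta .
\end{split}
\end{equation}
Fix $t\ge t_0$, and take $\kappa=\Delta_t$, $\ell=8\log(1/\eta_t)$ and
$s=t-\ell$. At time $s$ and $p=0$ we have
$x_1=|\Delta_s-\Delta_t|\le C\eta\ell$. Every element of $T-S$ is a difference
of vertices. Hence changing the momentum from $0$ to $p$ changes $X_1$ by at
most
$$
2|p|\,\nu\otimes\nu\Big(\sum_{a,x\in T}\sum_{b,y\in S}(|a-x|+|b-y|)\Big)
\le4|p|M_2(M_2\Xi)^{1/2}\le C|r_sp|M_2^2 .
$$
Thus $x_1\le C(\eta\ell+|q|e^{-\ell})$ throughout $[s,t]$. The last two
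inequalities in (\ref{triangle}) now give
$$
x_3(t)\le C\big(e^{-\alpha\ell}+(\eta\ell+|q|e^{-\ell})^2+\eta\big)
\le C\eta(1+|q|^2).\hspace*{20pt}\Box
$$
\medskip

{\em Proof of Proposition \ref{flow}.} The same integral governs both flows. By
(\ref{K}) and $d=4\alpha$,
$$
\alpha\hat\varphi K^{-5}=\tfrac14\nabla\cdot(qK^{-4}).
$$
The divergence theorem gives
$(2\pi)^{-d}\int_{\R^d}\alpha\hat\varphi K^{-5}dq=\Omega$. Hence, by
(\ref{poisson}),
\begin{equation}\label{loop}
\lambda w^2\int\hat\varphi_t(p)\,G^0_t(p,0)^5\,dp=\eta\,(\Omega+O(\eta)).
\end{equation}

We begin with $w$. The trees $T$ and $T^*$ meet exactly when
$x+u-y\in T-T'$. Therefore
$$
\calI(\zeta)=\int\hat\varphi_t(p)\;\nu\otimes\nu\big(\sigma_{T,T'}
\overline{\rho_T}\rho_{T'}\,e^{\zeta(n+n')}\big)\,dp .
$$
Replace $\sigma_{T,T'}$ by $\Delta\rho_T\overline{\rho_{T'}}$. By
Proposition~\ref{lln} and the Cauchy--Schwarz inequality, the error is
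$O(\eta^{1/2}M_2^2r^{-d})$. Then Proposition~\ref{green} shows that
$U(\psi)=\calI(Z_t(\psi))$ satisfies
\begin{equation}\label{U}
U(\psi)=\Delta\int\hat\varphi_t(p)\,G^0_t(p,\psi)^2\,dp
+O(\epsilon\Delta M_2^2r^{-d}),\qquad|\psi|\le\psi_t .
\end{equation}
From (\ref{moments}) and the chain rule,
$$
\partial_tw=-\frac\lambda2\Big(\frac{\calI'''(0)}{M_2^3}
-\frac{3M_3\calI''(0)}{M_2^4}\Big)
=-\frac\lambda2\big(U'''(0)-M_2U'(0)Z_t'''(0)\big).
$$
Proposition~\ref{green} at $p=0$ says that $Z_t'(\psi)=1/G_t(0,Z_t(\psi))$ is
within $O(\eta^{1/32}/M_2)$ of a linear function of $\psi$. By Cauchy's
estimate, $M_2Z_t'''(0)=O(\eta^{1/32}\psi_t^{-2})$. Apply Cauchy's estimate to
(\ref{U}) as well. Since $\partial_\psi^3(G^0)^2=24w^3(G^0)^5$ and
$\lambda M_2^2r^{-d}\psi_t^{-3}\asymp w\eta$, we obtain
$$
\partial_tw=-12\lambda\Delta w^3\int\hat\varphi_t(p)\,G^0_t(p,0)^5\,dp
+O(\epsilon\Delta w\eta).
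$$
With (\ref{loop}), this is the first equation of (1).

We turn to $\Delta$. Define the overlap $\omega$ and the function $f$ by
$$
\omega=\nu_S\big(|S|\,|(T-S)\cap(T^*-S)|\big),\qquad
f(T)=\nu_S\big(|S|\,|T-S|\big)-\Delta M_2|T| .
$$
Apply (\ref{master}) to both factors of $\nu$ in $\Delta M_2^2$, using
inclusion--exclusion for $|(T\cup T^*)-S|$. Subtracting
$2\Delta M_2\,\partial_tM_2$ leaves the exact identity
\begin{equation}\label{Delta}
\begin{split}
M_2^2\,\partial_t\Delta={}&-\lambda\langle(n+n')\omega\rangle
+\lambda\langle I(n+n')\omega\rangle\\
&-\lambda\big\langle I(n+n')(f(T)+f(T'))\big\rangle .
\end{split}
\end{equation}
Proposition~\ref{lln} at $p=0$ gives $\nu(f^2)\le C\eta M_2^3$. By (\ref{hit})
and the Cauchy--Schwarz inequality, the third term is $O(\eta^{3/2}M_2^2)$.

In the first term, Parseval's identity gives
$$
\langle(n+n')\omega\rangle=\int\hat\varphi_t(p)\;
\nu^{\otimes3}\big((n+n')|S|\,\sigma_{T,S}\overline{\rho_T}\;
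\overline{\sigma_{T',S}}\rho_{T'}\big)\,dp .
$$
Replace the two factors $\sigma$ one at a time, using Proposition~\ref{lln} and
$|\sigma_{T,S}|\le|T||S|$. The error is
$O(\eta^{1/2}r^{-d}M_2^3N^2)=O(\eta^{3/2}M_2^2/\lambda)$. What remains is
$2\Delta^2\int\hat\varphi_t\,G\,(\partial_\zeta G)^2\,dp$, evaluated at
$\zeta=0$. By Proposition~\ref{green} and Cauchy's estimate,
$$
\partial_\zeta G(p,0)=M_2w\,G^0(p,0)^2+O\big(\eta^{1/32}(1+|q|^2)M_2^3w\big).
$$
So (\ref{loop}) shows that the first term of (\ref{Delta}) is
$-2\Omega\Delta^2\eta M_2^2(1+O(\epsilon))$.

It remains to bound the second term. Let
$$
Q(v)=\nu\big(|S|\,\#\{(a,b)\in S\times S:\ a-b=v\}\big).
$$
Then $Q(0)=M_2$ and $\omega\le\sum_{a\in T,\,b\in T^*}Q(a-b)$. Dropping the
terms containing $I$ from (\ref{master}) gives
$$
\partial_tQ(v)\le\lambda M_2Q(v)+2\lambda(\varphi_t*P)(v),
$$
where $P\ge0$ and $\|P\|_1=M_2M_3$. Let $Q^\circ$ be the restriction of $Q$ to
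$v\ne0$. It vanishes at $t=0$. Since $\|\varphi_t\|_{3/2}\le Cr^{-d/3}$, the
source term has $\ell^{3/2}$ norm $O(M_3r^{-d/3})$. This bound grows at rate
$\frac53\alpha+O(L^{-d})$, which exceeds $\lambda M_2$. Hence
$$
\|Q^\circ\|_{3/2}\le CM_3r^{-d/3}.
$$
For fixed $T,T',x,y$, at most $nn'$ values of $u$ have $I=1$. By H\"older's
inequality,
$$
\sum_u\varphi_t(u)I\omega\le Cr^{-d}nn'\big(M_2+(nn')^{1/3}M_3r^{-d/3}\big).
$$
It follows that the second term of (\ref{Delta}) is
$O((\eta/N+\eta^{4/3})M_2^2)$. As $1/N\le\eta$, this is
$O(\epsilon\Delta^2\eta M_2^2)$, and (1) is proved.

To prove (2), note that $w_0=z_0^{-2}=1+O(L^{-d})$ and $\Delta_0=1$. Both $w$
and $\Delta$ have derivatives $O(L^{-d})$, so both equal $1+O(L^{-d/2})$ at
$t_0$. As long as $\Delta\ge\frac12w^{1/4}$, we have
$\Delta\ge\frac12\eta^{1/8}$, and so
$$
\epsilon\le5\eta^{1/32}\le CL^{-d/32}.
$$
Then (1) gives $\partial_t\log(\Delta w^{-1/4})=\Omega g(1+O(\epsilon))>0$.
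Therefore the condition $\Delta\ge\frac12w^{1/4}$ holds for all $t\ge t_0$.
Since $g=L^{-d}\Delta w^2$, (1) also gives
$$
\partial_tg^{-1}=26\,\Omega\,(1+O(\epsilon)).
$$
Thus $g=O(1/t)$. From $g\ge\frac12\eta^{9/8}$ we get $\epsilon=O(t^{-1/36})$.
Substituting this back,
$$
g=\frac{1+O(t^{-1/36})}{26\,\Omega t},\qquad
\partial_t\log w=-\frac6{13t}+O(t^{-37/36}).
$$
The last error term is integrable, and (2) follows. \done

\end{document}
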